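# Modular forms of small weight and linear systems on modular curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider holomorphic modular forms of real weight $k$, with arbitrary unitary multiplier systems, on all congruence subgroups of $PSL_2(\mathbb Z)$. We ask for which $k$ the dimensions of these spaces are bounded. We prove that the dimension is at most $2^{1/\varepsilon}$ for $k=25/64-\varepsilon$, independently of the group and of the multiplier system. Under Selberg's eigenvalue conjecture we get the complete answer: the dimensions are bounded if and only if $k<1/2$.

In geometric terms, a linear system of large dimension on a modular curve of index $D$ has degree at least $(25/64-o(1))D/12$. Under Selberg's conjecture the bound is $(1/2-o(1))D/12$, which is twice the bound of Bourguignon, Li and Yau. Theta-constants show that it cannot be improved.

These results follow from an inequality which holds for every Fuchsian group of finite covolume. We also apply it to Shimura curves and to small eigenvalues of twisted Laplacians.

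## § 0. Introduction

We begin with the problem and the answer.

The Riemann–Roch theorem does not determine the dimension of a space of modular forms of weight $0<k<1$. Put

$$
B(k)=\sup_{\Gamma,J}\ \dim M_k(\Gamma,J),
\tag{0.1}
$$

where $\Gamma$ runs over the congruence subgroups of $PSL_2(\mathbb Z)$ and $J$ runs over all unitary factors of automorphy of weight $k$. We impose no congruence condition on $J$, and its multiplier system may have infinite order. Unary theta-series give $B(1/2)=\infty$. The problem is whether large spaces of modular forms can appear in a smaller weight.

This is also a problem about special divisors. Let $X_\Gamma$ be the modular curve of $\Gamma$ and $D_\Gamma=[PSL_2(\mathbb Z):\Gamma]$. Let $d_r(X_\Gamma)$ be the least degree of a line bundle with at least $r+1$ independent sections. Thus $d_1$ is the gonality. Put

$$
\kappa_r=\inf_\Gamma\ \frac{12\,d_r(X_\Gamma)}{D_\Gamma}.
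\tag{0.2}
$$

The sequence $\kappa_r$ does not decrease, and the problem is to find its limit. We prove (Theorems 4.1 and 4.3) that

$$
B\Bigl(\frac{25}{64}-\varepsilon\Bigr)\le 2^{1/\varepsilon},
\qquad
\frac{25}{64}-\frac1{\log_2(r+1)}\le \kappa_r\le\frac r{2r+3}.
\tag{0.3}
$$

If Selberg's conjecture $\lambda_1\ge 1/4$ holds, then

$$
\frac3{4\varepsilon}-\frac32\le B\Bigl(\frac12-\varepsilon\Bigr)\le \varepsilon^{-1/\varepsilon},
\qquad
\lim_{r\to\infty}\kappa_r=\frac12 .
\tag{0.4}
$$

Thus we settle the problem unconditionally for $k<25/64$. For $25/64\le k<1/2$ we settle it only under Selberg's conjecture. The length $7/64$ of this interval is the exponent of Kim and Sarnak [KS].

The first eigenvalue was related to the gonality by Yang and Yau [YY]. Zograf [Z] and Abramovich [A] applied this to modular curves. With the estimate $\lambda_1\ge 975/4096$ of [KS], their result is $\kappa_1\ge 975/8192$.

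Bourguignon, Li and Yau [BLY] treated linear systems of any dimension. For a system of dimension $r$ and weight $k$ (see Lemma 1.1), their inequality reads

$$
k\ge \frac r{r+1}\,\lambda_1 .
\tag{0.5}
$$

It gives the threshold $0.238\ldots$, where (0.3) gives $0.390\ldots$. Under Selberg's conjecture it gives $1/4$. Ros [Ro] and Karpukhin and Vinokurov [KV] refined (0.5) by means of the Gauss map. By our computation, their refinement replaces $1/4$ by about $0.28$. The counting method of Sarnak and Xue [SX] gives bounds which grow like a power of $D_\Gamma$.

Our inequality is stronger than (0.5) for every $r\ge2$. We do not improve the bound for the gonality itself. The examples which give the upper bound for $\kappa_r$ are classical theta-constants. Ibukiyama [Ib] studied them as forms of rational weight.

We now describe the argument. Let $f_1,\dots,f_d$ be orthonormal forms of weight $k$, and put

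$$
F=y^{k/2}\,{}^t(f_1,\dots,f_d),\qquad \Phi=\frac{FF^*}{|F|}.
$$

The multiplier system cancels in $\Phi$. So the entries of $\Phi$ are functions on the modular curve itself, where the spectral gap is known.

By the mean value theorem for holomorphic functions, the correlation of the values of $\Phi$ at hyperbolic distance $\rho$ is at least $\cosh^{-2k}(\rho/2)$. This decays like $e^{-k\rho}$. On the other hand, the constant functions carry at most the fraction $1/d$ of $\|\Phi\|^2$. If $\lambda_1\ge s(1-s)$ with $s\le 1/2$, the correlation of the remaining part is $O(\rho e^{-s\rho})$. For $k<s$ these facts are compatible only when $d$ is bounded. The limit $\rho\to0$ gives (0.5), and large $\rho$ gives (0.3) and (0.4).

Several related ideas are known. Burger and Sarnak [BS] proved that the congruence spectrum is stable under tensor products. Our inequality can be viewed as a quantitative form of this principle, with a large multiplicity in place of Hecke translations. Kravchuk, Mazáč and Pal [KMP] bound $\lambda_1$ by using the spectral decomposition of products of holomorphic forms and their conjugates. Squaring a system of vectors and comparing its local and global correlations is a method from spectral graph theory (see [BRS], [BHSV]). We prove below the statements of this kind that we need.

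In § 5 we consider compact Riemann surfaces and Shimura curves. In § 6 we extend the inequality to non-holomorphic forms.

## § 1. Modular forms of real weight and linear systems

Let $\mathbb H=\{\tau=x+iy\mid y>0\}$, and let $\Gamma\subset PSL_2(\mathbb R)$ be a discrete subgroup such that $Y=\Gamma\backslash\mathbb H$ has finite area $A$. We denote by $X$ the compact Riemann surface obtained from $Y$ by adding the cusps. All scalar products of functions on $Y$ are taken with respect to the probability measure

$$
d\mu=\frac{dx\,dy}{A\,y^2}.
$$

For a subgroup of index $D$ in $PSL_2(\mathbb Z)$ we have $A=\pi D/3$.

A *unitary factor of automorphy of weight* $k\in\mathbb R$ is a function $J(\gamma,\tau)$ on $\Gamma\times\mathbb H$, holomorphic in $\tau$, such that

$$
J(\gamma\delta,\tau)=J(\gamma,\delta\tau)J(\delta,\tau),\qquad
|J(\gamma,\tau)|^2=\bigl(\operatorname{Im}\tau/\operatorname{Im}\gamma\tau\bigr)^k .
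$$

If $f(\gamma\tau)=J(\gamma,\tau)f(\tau)$ for all $\gamma\in\Gamma$, then $y^k|f|^2$ is a function on $Y$. The space $M_k(\Gamma,J)$ consists of the holomorphic $f$ with this transformation law for which this function is $O(y^k)$ at every cusp, after the cusp is moved to $\infty$.

For $k<1$ we have $\int_1^\infty y^{k-2}dy<\infty$. Hence the Petersson product

$$
(f,g)=\int_Y f\,\overline g\,y^k\,d\mu
$$

is defined on the whole space $M_k(\Gamma,J)$.

The following correspondence is standard. We include a proof because we allow cusps and elliptic points.

**Lemma 1.1.**

(a) *Let $L$ be a line bundle of degree $n>0$ on $X$, and let $k=4\pi n/A$. Then $H^0(X,L)$ embeds in $M_k(\Gamma,J)$ for some $J$.*

(b) *If $\dim M_k(\Gamma,J)\ge d>0$, then $X$ has a line bundle $L$ with $h^0(L)\ge d$ and $\deg L\le kA/4\pi$.*

*Proof.* (a) The form $\omega=\frac k{4\pi}y^{-2}dx\,dy$ defines a measure of mass $n$ on $X$ without atoms. Solving the Poisson equation on $X$, we get a possibly singular Hermitian metric on $L$ with curvature current $\omega$.

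Near a point of $X$ we have $\omega=-\frac i{2\pi}\partial\overline\partial\log R$ as currents, with $R$ chosen as follows. At a point of $Y$ we take $R=(1-|z|^2)^k$, where $z$ is the disc coordinate on $\mathbb H$ centered above this point. At a cusp we take $R=y^k$. No atom appears at a cusp, since $y$ is a constant multiple of $\log(1/|q|)$ for a local parameter $q$. By Weyl's lemma, the squared norm of a local frame of $L$ is $Re^h$ with $h$ harmonic.

The pull-back of $L$ to $\mathbb H$ has a holomorphic frame $e$. By the local description, $\log(|e|^2y^{-k})$ is harmonic on $\mathbb H$. Since $\mathbb H$ is simply connected, we can choose $e$ so that $|e|^2=y^k$. The action of $\Gamma$ on $e$ defines a unitary factor $J$ of weight $k$. A section of $L$ has the form $fe$, and its squared norm $y^k|f|^2$ is $O(y^k)$ at the cusps. Thus $f\in M_k(\Gamma,J)$.

(b) Take $0\ne f_0\in M_k(\Gamma,J)$. Let $\nu_P\ge0$ be its order at $P\in X$, measured in a local parameter of $X$. These are real numbers, and $\sum_P\nu_P=kA/4\pi$ by the valence formula. For $f\in M_k(\Gamma,J)$, the quotient $f/f_0$ is a meromorphic function on $X$ of order at least $-\nu_P$ at $P$. So we can take $L=\mathcal O\bigl(\sum_P\lfloor\nu_P\rfloor P\bigr)$. $\square$

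## § 2. Spherical means

For $\tau\in\mathbb H$ and $T>0$ we consider the circle

$$
C_T(\tau)=\bigl\{w\in\mathbb H\ \big|\ |w-\overline\tau|^2=4e^T\operatorname{Im}\tau\operatorname{Im}w\bigr\}.
\tag{2.1}
$$

It has center $\tau$ and hyperbolic radius $\rho$, where $e^T=\cosh^2(\rho/2)$. In the coordinate $z=(w-\tau)/(w-\overline\tau)$ it is given by $|z|^2=1-e^{-T}$. We denote by $dw$ the rotation-invariant probability measure on this circle and put

$$
(M_Tu)(\tau)=\int_{C_T(\tau)}u(w)\,dw .
$$

We use the following facts (see [Iw, Chs. 1 and 7]). The operator $M_T$ is self-adjoint of norm $1$ on $L^2(Y)$. It is a function of the Laplacian $\Delta=-y^2(\partial_x^2+\partial_y^2)$. At the point $s(1-s)$ of the spectrum it takes the value

$$
\varphi_s(T)=\frac1{2\pi}\int_0^{2\pi}(\cosh\rho+\sinh\rho\cos\theta)^{-s}d\theta
=e^{-sT}\,{}_2F_1(s,s;1;1-e^{-T}),
\tag{2.2}
$$

and $\varphi_s=\varphi_{1-s}$.

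The spectrum of $\Delta$ below $1/4$ consists of finitely many eigenvalues

$$
\lambda_j=s_j(1-s_j),\qquad 0=s_0<s_1\le s_2\le\dots<\tfrac12 .
$$

We choose real orthonormal eigenfunctions $u_j$ for them. For $0<s\le1/2$ we put

$$
m(s)=\#\{j\ge 0\mid s_j<s\}.
$$

Thus $m(s)=1$ means that $\Delta$ has no spectrum in the interval $(0,s(1-s))$.

**Lemma 2.1.** *Let $0\le s\le 1/2$.*

(a) *If $\sigma(1-\sigma)$ is real and at least $s(1-s)$, then $|\varphi_\sigma(T)|\le\varphi_s(T)\le1$.*

(b) $\varphi_s(T)\le(1+T/\pi)\,e^{-sT}$.

(c) *If $s\le 25/64$, then $\varphi_s(T)\le 3e^{-sT}$.*

*Proof.* (a) By the integral in (2.2), $\varphi_s(T)$ is a positive convex function of real $s$. It is symmetric about $1/2$, so it does not increase on $[0,1/2]$. Also $\varphi_0=1$. The same integral gives $|\varphi_\sigma|\le\varphi_{1/2}$ for $\operatorname{Re}\sigma=1/2$.

(b) We have ${}_2F_1(s,s;1;t)=\sum_{n\ge0}a_n(s)^2t^n$, where $a_n(s)=s(s+1)\cdots(s+n-1)/n!$. For $n\ge1$,

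$$
a_n(s)^2\le a_n(1/2)^2=16^{-n}\binom{2n}n^2\le\frac1{\pi n}.
$$

Hence the series is at most $1-\pi^{-1}\log(1-t)$. It remains to put $t=1-e^{-T}$.

(c) For $n\ge1$,

$$
a_n(s)=s\prod_{j=2}^n\Bigl(1-\frac{1-s}j\Bigr)\le s\Bigl(\frac{n+1}2\Bigr)^{s-1}.
$$

Comparing the sum over $n\ge2$ with an integral, we get

$$
\sum_{n\ge0}a_n(s)^2\le1+s^2\Bigl(1+\frac2{1-2s}\Bigr).
$$

The right side increases with $s$. For $s=25/64$ it equals $1+\frac{625}{4096}\cdot\frac{71}7<3$. $\square$

## § 3. The basic inequality

We use the standard Hermitian product $\langle\ ,\ \rangle$ and norm $|\cdot|$ on $\mathbb C^d$. We use the same notation for the Hilbert–Schmidt product and norm of matrices.

We call a continuous map $F={}^t(F_1,\dots,F_d):\mathbb H\to\mathbb C^d$ an *orthonormal system* if all the functions $F_i\overline{F_j}$ are $\Gamma$-invariant and

$$
\int_YF_i\overline{F_j}\,d\mu=\delta_{ij}.
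$$

For such a system the function $|\langle F(w),F(\tau)\rangle|$ is invariant under the diagonal action of $\Gamma$. We put

$$
\beta_F(T)=\frac1d\int_Y\int_{C_T(\tau)}|\langle F(w),F(\tau)\rangle|\,dw\,d\mu(\tau).
\tag{3.1}
$$

**Lemma 3.1.** *Let $0<k<1$, and let $f_1,\dots,f_d\in M_k(\Gamma,J)$ be orthonormal. Then $F=y^{k/2}\,{}^t(f_1,\dots,f_d)$ is an orthonormal system, and*

$$
\beta_F(T)\ge e^{-kT/2}.
$$

*Proof.* The first assertion follows from the definitions. Fix $\tau$. The number $(w-\overline\tau)/2i$ has positive real part, so

$$
w\mapsto f_j(w)\Bigl(\frac{w-\overline\tau}{2i}\Bigr)^k
$$

is holomorphic on $\mathbb H$. By the mean value theorem in the coordinate $z$, its mean over $C_T(\tau)$ is $f_j(\tau)(\operatorname{Im}\tau)^k$. By (2.1), the second factor has absolute value $(e^T\operatorname{Im}\tau\operatorname{Im}w)^{k/2}$ on this circle. Put $\theta(\tau,w)=\arg\frac{w-\overline\tau}{2i}$. We obtain

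$$
\int_{C_T(\tau)}e^{ik\theta(\tau,w)}F(w)\,dw=e^{-kT/2}F(\tau).
\tag{3.2}
$$

Taking the scalar product with $F(\tau)$ gives

$$
\int_{C_T(\tau)}|\langle F(w),F(\tau)\rangle|\,dw\ge e^{-kT/2}|F(\tau)|^2 .
$$

Now integrate over $Y$ and use $\int_Y|F|^2d\mu=d$. $\square$

**Proposition 3.2.** *For every orthonormal system $F$ with $d$ components, every $0<s\le1/2$ and every $T>0$,*

$$
d\,\bigl(\beta_F(T)^2-\varphi_s(T)\bigr)\le\sum_{s_j<s}\bigl(\varphi_{s_j}(T)-\varphi_s(T)\bigr).
\tag{3.3}
$$

*Proof.* Put $\Phi=FF^*/|F|$, and $\Phi=0$ at the zeros of $F$. This is a function on $Y$ with values in Hermitian matrices. It satisfies

$$
|\Phi|=|F|,\qquad
\langle\Phi(w),\Phi(\tau)\rangle\,|F(w)|\,|F(\tau)|=|\langle F(w),F(\tau)\rangle|^2 .
\tag{3.4}
$$

In particular, $\|\Phi\|^2=d$ and $\langle\Phi(w),\Phi(\tau)\rangle\ge0$. We let $M_T$ act on the entries of $\Phi$ and estimate $(M_T\Phi,\Phi)$ from both sides.

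Apply the Cauchy–Schwarz inequality to the double integral (3.1). By (3.4),

$$
d^2\beta_F(T)^2\le(M_T\Phi,\Phi)\cdot\bigl(M_T|F|,|F|\bigr)\le d\,(M_T\Phi,\Phi).
$$

Thus

$$
(M_T\Phi,\Phi)\ge d\,\beta_F(T)^2 .
\tag{3.5}
$$

Next we show that for every real $u\in L^2(Y)$ of norm $1$, the matrix $P(u)=\int_Y\Phi\,u\,d\mu$ satisfies

$$
|P(u)|^2\le1 .
\tag{3.6}
$$

This matrix is Hermitian. If $U$ is a constant unitary matrix, then $UF$ is again an orthonormal system, and replacing $F$ by $UF$ replaces $P(u)$ by $UP(u)U^*$. So we may assume that $P(u)$ is diagonal. Integrating over the set where $F\ne0$, we have

$$
P(u)_{ii}^2=\Bigl(\int\frac{|F_i|^2}{|F|}\,u\,d\mu\Bigr)^2
\le\int|F_i|^2d\mu\cdot\int\frac{|F_i|^2}{|F|^2}\,u^2d\mu
=\int\frac{|F_i|^2}{|F|^2}\,u^2d\mu .
$$

Summing over $i$ gives (3.6).

Finally, write

$$
\Phi=\sum_{s_j<s}P(u_j)\,u_j+\Phi' .
$$

The entries of $\Phi'$ lie in the spectral subspace of $\Delta$ corresponding to $[s(1-s),\infty)$. By Lemma 2.1(a), $(M_T\Phi',\Phi')\le\varphi_s(T)\|\Phi'\|^2$. Moreover, $\|\Phi'\|^2=d-\sum_{s_j<s}|P(u_j)|^2$. Therefore

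$$
(M_T\Phi,\Phi)\le d\,\varphi_s(T)+\sum_{s_j<s}|P(u_j)|^2\bigl(\varphi_{s_j}(T)-\varphi_s(T)\bigr).
$$

The differences in the last sum are non-negative by Lemma 2.1(a). So (3.5) and (3.6) give (3.3). $\square$

**Theorem 3.3.** *Let $\Gamma$ be a Fuchsian group of finite covolume, let $0<k<s\le1/2$, and put $\varepsilon=s-k$. For every unitary factor of automorphy $J$ of weight $k$,*

$$
\dim M_k(\Gamma,J)\le\varepsilon^{-1/\varepsilon}\,m(s).
\tag{3.7}
$$

*If $s\le25/64$, then*

$$
\dim M_k(\Gamma,J)\le2^{1/\varepsilon}\,m(s).
\tag{3.8}
$$

*Proof.* Take $d$ orthonormal forms. By Lemma 3.1, Proposition 3.2 and Lemma 2.1(a),

$$
d\,\bigl(e^{-kT}-\varphi_s(T)\bigr)\le m(s)\qquad\text{for all }T>0 .
\tag{3.9}
$$

Put $v=1/\varepsilon>2$ and $T=2v\log v$. Then $e^{\varepsilon T}=v^2$. Since $\log v\le v/e$, we have

$$
2+\frac T\pi\le\frac{v^2}2+\frac{2v^2}{\pi e}<v^2 .
$$

By Lemma 2.1(b),

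$$
e^{-kT}-\varphi_s(T)\ge e^{-sT}\Bigl(v^2-1-\frac T\pi\Bigr)\ge e^{-sT}\ge e^{-T/2}=v^{-v}.
$$

This proves (3.7).

If $s\le25/64$, we choose $T$ so that $e^{\varepsilon T}=4$. By Lemma 2.1(c),

$$
e^{-kT}-\varphi_s(T)\ge e^{-sT}\ge e^{-T/2}=2^{-1/\varepsilon}.
$$

This proves (3.8). $\square$

**Remark 3.4.** Suppose that $m(s)=1$, and put $\lambda=s(1-s)$. For $d$ independent forms of weight $0<k<1$, Lemma 3.1 and Proposition 3.2 give

$$
e^{-kT}\le\frac1d+\Bigl(1-\frac1d\Bigr)\varphi_s(T)\qquad\text{for all }T>0 .
\tag{3.10}
$$

Put $t=e^T-1$. Then

$$
e^{-kT}=1-kt+\frac{k(k+1)}2t^2+\dots,\qquad
\varphi_s(T)={}_2F_1(s,1-s;1;-t)=1-\lambda t+\frac{\lambda(\lambda+2)}4t^2+\dots .
$$

The linear terms of (3.10) give $k\ge\lambda(d-1)/d$, which is (0.5). If equality holds here, the quadratic terms give $k\le\lambda/2$, that is, $d\le2$. Thus (3.10) is strictly stronger than (0.5) for all $d\ge3$.

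## § 4. Modular curves and theta-constants

Now let $\Gamma$ be a congruence subgroup of $PSL_2(\mathbb Z)$. Kim and Sarnak [KS] proved that all non-zero eigenvalues of $\Delta$ on $Y$ are at least

$$
\frac{975}{4096}=\frac{25}{64}\cdot\frac{39}{64}.
$$

In our notation, $m(25/64)=1$. Selberg's conjecture [Se] states that $m(1/2)=1$. So Theorem 3.3 gives

**Theorem 4.1.**

(a) *For $0<\varepsilon<25/64$ we have $B(25/64-\varepsilon)\le2^{1/\varepsilon}$.*

(b) *If Selberg's conjecture holds, then $B(1/2-\varepsilon)\le\varepsilon^{-1/\varepsilon}$ for $0<\varepsilon<1/2$.*

To see that $1/2$ is the correct limit, we recall the construction of forms of rational weight from theta-constants (compare [Ib]).

**Proposition 4.2.** *Let $N\ge3$ be odd, $k>0$ and $k\ge\frac12-\frac3{2N}$. Then the principal congruence subgroup $\Gamma(8N)$ has a unitary factor of automorphy $J$ of weight $k$ such that*

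$$
\dim M_k(\Gamma(8N),J)\ge\frac{N-1}2 .
$$

*Proof.* For a function $c$ on $\mathbb Z/4N\mathbb Z$ put

$$
\vartheta_c(\tau)=\sum_{n\in\mathbb Z}c(n)\,q^{n^2/8N},\qquad q=e^{2\pi i\tau}.
$$

All these series are modular forms of weight $1/2$ on $\Gamma(8N)$ with the same factor of automorphy (see [Sh, § 2], [EZ, § 5]). The substitution $\tau\mapsto\tau+1$ multiplies $c(n)$ by $e^{2\pi in^2/8N}$. Moreover,

$$
\vartheta_c(-1/\tau)=\sqrt{\tau/i}\ \vartheta_{\widehat c}(\tau),
$$

where $\widehat c$ is the unitary Fourier transform of $c$.

Let $W$ be the space of even functions $c$ which vanish on even residues and satisfy $c(n+2N)=-c(n)$. The Fourier transform interchanges the last two conditions, so it preserves $W$. For odd $n$,

$$
(n+2N)^2-n^2=4N(n+N)\equiv0\pmod{8N}.
$$

So multiplication by $e^{2\pi in^2/8N}$ also preserves $W$. Hence the space $\{\vartheta_c\mid c\in W\}$ is invariant under the weight $1/2$ action of the full modular group. All its elements are $O(q^{1/8N})$. It contains the series

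$$
\sum_{n\in\mathbb Z}(-1)^nq^{(2Nn+a)^2/8N}=q^{a^2/8N}+\dots,\qquad a=1,3,\dots,N-2,
$$

which are linearly independent.

The Dedekind function $\eta=q^{1/24}\prod_{n\ge1}(1-q^n)$ has no zeros in $\mathbb H$, so its real powers are defined. The functions $\vartheta_c\,\eta^{2k-1}$, $c\in W$, have a common unitary factor of automorphy of weight $k$ on $\Gamma(8N)$. After any substitution from the full modular group, their order in $q$ is at least

$$
\frac1{8N}+\frac{2k-1}{24}\ge0 .
$$

Thus they belong to $M_k(\Gamma(8N),J)$. $\square$

In particular, $B(k)=\infty$ for all $k\ge1/2$. For $k=1/2-\varepsilon$ we take the largest odd $N\le3/(2\varepsilon)$ and get the lower bound in (0.4). Together with Theorem 4.1(b), this shows that, under Selberg's conjecture, $B(k)$ is finite exactly for $k<1/2$.

**Theorem 4.3.** *Let $\Gamma$ be a congruence subgroup of index $D$ in $PSL_2(\mathbb Z)$, and let $r\ge1$.*

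(a) *We have*

$$
d_r(X_\Gamma)\ge\Bigl(\frac{25}{64}-\frac1{\log_2(r+1)}\Bigr)\frac D{12}.
$$

(b) *If $\Gamma\subset\Gamma(8(2r+3))$, then*

$$
d_r(X_\Gamma)\le\frac r{2r+3}\cdot\frac D{12}.
$$

(c) *If Selberg's conjecture holds, then*

$$
\kappa_r=\frac12-O\Bigl(\frac{\log\log r}{\log r}\Bigr)\qquad\text{as }r\to\infty .
$$

*Proof.* Put $k=12\,d_r(X_\Gamma)/D>0$. By Lemma 1.1(a), $\dim M_k(\Gamma,J)\ge r+1$ for some $J$.

(a) We may assume that $\varepsilon=25/64-k$ is positive. Then $r+1\le2^{1/\varepsilon}$ by Theorem 4.1(a). Thus $\varepsilon\le1/\log_2(r+1)$.

(b) Apply Proposition 4.2 with $N=2r+3$ and the weight $\frac12-\frac3{2N}=\frac r{2r+3}$. This gives $r+1$ independent forms, which are also forms on $\Gamma$. Now use Lemma 1.1(b).

(c) If $\varepsilon=1/2-k$ is positive, Theorem 4.1(b) gives

$$
\log(r+1)\le\frac1\varepsilon\log\frac1\varepsilon .
$$

Hence $\varepsilon=O(\log\log r/\log r)$, uniformly in $\Gamma$. On the other hand, $\kappa_r<1/2$ by (b). $\square$

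**Remark 4.4.** The genus $g$ of $X_\Gamma$ satisfies $g-1\le D/12$. So on every modular curve, a divisor of degree at most $(25/64-\varepsilon)(g-1)$ has at most $2^{1/\varepsilon}$ independent sections. In particular, at every point of $X_\Gamma$, including the cusps, the Weierstrass semigroup has at most $2^{1/\varepsilon}$ elements not exceeding $(25/64-\varepsilon)(g-1)$.

## § 5. The second example: compact Riemann surfaces and Shimura curves

Nothing in §§ 1–3 uses arithmetic or the existence of cusps. We briefly give the results for compact quotients.

Let $X$ be a compact Riemann surface of genus $g\ge2$ with its hyperbolic metric. Then $A=4\pi(g-1)$, and a line bundle of degree $n$ corresponds to the weight $n/(g-1)$. The function $\varepsilon^{-1/\varepsilon}$ decreases on $(0,1/2)$, and a line bundle of non-positive degree has at most one independent section. So Lemma 1.1(a) and Theorem 3.3 give

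**Theorem 5.1.** *Let $0<\varepsilon<s\le1/2$, and let $L$ be a line bundle on $X$ with $\deg L\le(s-\varepsilon)(g-1)$. Then the Laplacian of $X$ has at least $\varepsilon^{1/\varepsilon}h^0(L)$ eigenvalues in the interval $[0,s(1-s))$, counted with multiplicity.*

For example, suppose that a sequence of curves carries line bundles with $h^0(L)\to\infty$ and $\deg L/(g-1)\to k<1/2$. Then

$$
\limsup\lambda_1\le k(1-k),
$$

whereas (0.5) gives only $\limsup\lambda_1\le k$.

Now take a quaternion algebra over a totally real field which is split at exactly one infinite place. Let $\Gamma$ be a Fuchsian group containing a congruence subgroup of its group of elements of norm one. By the Jacquet–Langlands correspondence [JL] and the theorem of Blomer and Brumley [BB], the non-zero eigenvalues of $\Delta$ on $\Gamma\backslash\mathbb H$ are again at least $975/4096$. Thus Lemma 1.1(a) and (3.8) give

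**Corollary 5.2.** *Let $X$ be a Shimura curve of this kind, of hyperbolic area $A$, and let $0<\varepsilon<25/64$. If*

$$
\deg L\le\Bigl(\frac{25}{64}-\varepsilon\Bigr)\frac A{4\pi},
$$

*then $h^0(X,L)\le2^{1/\varepsilon}$. The bound does not depend on the field, the algebra or the level.*

## § 6. Appendix: Small eigenvalues for arbitrary multiplier systems

Let $0\le k<1$, and let $J$ be a unitary factor of automorphy of weight $k$. We consider the operator

$$
\Delta_k=-y^2(\partial_x^2+\partial_y^2)+iky\,\partial_x
$$

on square integrable functions satisfying

$$
u(\gamma\tau)=\frac{J(\gamma,\tau)}{|J(\gamma,\tau)|}\,u(\tau).
$$

Its spectrum is bounded below by $\frac k2(1-\frac k2)$. For $f\in M_k(\Gamma,J)$, the function $y^{k/2}f$ is an eigenfunction with exactly this eigenvalue.

Selberg [Se] observed that no spectral gap holds uniformly in $J$, even on a fixed congruence subgroup: characters close to the trivial one give arbitrarily small eigenvalues. We show that the number of such eigenvalues is bounded.

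**Statement 6.1.** *Let $0<2\sigma<s\le1/2$ and $\varepsilon=s-2\sigma$. The number of eigenvalues of $\Delta_k$ not exceeding $\sigma(1-\sigma)$ is at most $\varepsilon^{-1/\varepsilon}m(s)$.*

*Proof.* Let $u$ be an eigenfunction with eigenvalue $\alpha(1-\alpha)$, where $k/2\le\alpha\le\sigma$. Fix $\tau$. Using the coordinate $z$ of § 2 and the function $\theta$ of § 3, write

$$
e^{ik\theta(\tau,w)}u(w)=(1-|z|^2)^{k/2}h(z).
$$

Put $a=\alpha-k/2\ge0$. The eigenvalue equation becomes

$$
(1-|z|^2)^{2-k}\,\partial_z\bigl((1-|z|^2)^k\,\partial_{\overline z}h\bigr)+a(1-k-a)\,h=0 .
$$

The mean of $h$ over the circle $|z|^2=t$ satisfies the same equation. Write this mean as $(1-t)^aG(t)$. Then

$$
t(1-t)G''+\bigl(1-(1+k+2a)t\bigr)G'-a(a+k)G=0 .
$$

Since $G$ is regular at $0$, we have $G(t)=u(\tau)\,{}_2F_1(a,a+k;1;t)$. Thus, in place of (3.2),

$$
\int_{C_T(\tau)}e^{ik\theta(\tau,w)}u(w)\,dw
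=e^{-\alpha T}\,{}_2F_1(a,a+k;1;1-e^{-T})\,u(\tau).
$$

The hypergeometric series has non-negative coefficients. So the factor in front of $u(\tau)$ is at least $e^{-\sigma T}$.

Now let the components of $F$ be $d$ orthonormal eigenfunctions with eigenvalues at most $\sigma(1-\sigma)$. Then $F$ is an orthonormal system. As in Lemma 3.1, the last formula gives $\beta_F(T)\ge e^{-\sigma T}$. By Proposition 3.2, the inequality (3.9) holds with $2\sigma$ in place of $k$. The proof of (3.7) then applies without change. $\square$

For congruence subgroups we get a bound independent of $\Gamma$, $k$ and $J$ for every $\sigma<25/128$. Under Selberg's conjecture we get one for every $\sigma<1/4$. That is, for every $\delta>0$ the number of eigenvalues below $3/16-\delta$ is then uniformly bounded. The constant $3/16$ cannot be increased, since the theta-series of § 4 give the eigenvalue $3/16$ of $\Delta_{1/2}$ with unbounded multiplicity.
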